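\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,mathrsfs}
\usepackage{times}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\pl}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\M}{\mathscr{M}}
\newcommand{\I}{\mathscr{I}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dv}{\operatorname{div}}

\title[Uniqueness of stationary black holes]{Uniqueness of stationary black holes with flat or hyperbolic conformal infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a no-hair theorem for vacuum black holes with negative cosmological constant and non-spherical horizons, without assuming staticity. In four dimensions, a smooth stationary black hole whose infinity and bifurcate horizon have the same genus $\ge2$ is a Kottler spacetime. In genus one, a black hole with a bifurcate Killing horizon is a boosted Kottler spacetime. Only one Killing field is used, and it is allowed to be spacelike in the interior or at infinity. The main step is a staticity theorem that holds in every dimension.
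\end{abstract}

\maketitle

\section{Introduction}

Let $\bar M$ be a compact, connected, oriented manifold of dimension $n\ge3$ with interior $M$. Suppose that $\pl\bar M=\Sigma\sqcup N$, where $\Sigma$ is connected and $N\neq\emptyset$. By a {\it stationary black hole} we mean a metric
\begin{equation}\label{metric}
\g=-V^2ds^2+g_{ij}(dx^i+Y^ids)(dx^j+Y^jds),\qquad \Ric(\g)=-n\g,
\end{equation}
on $\M=\R\times M$, with coefficients independent of $s$, that satisfies the boundary conditions of Definition \ref{def}. The lapse $V>0$ tends to zero at the horizon $N$. The conformal boundary is $(\R\times\Sigma,-dt^2+g_0)$, where $\Ric(g_0)=(n-2)kg_0$ and $k\in\{1,0,-1\}$. There the Killing field $\xi=\pl_s$ equals $\pl_t+v$, with $v$ a Killing field of $g_0$. We say that $\xi$ {\it generates the horizon} if $Y=0$ on $N$. No condition is placed on the sign of $\g(\xi,\xi)$.

The models for $k\le0$ are the {\it boosted Kottler spacetimes}
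\begin{equation}\label{kottler}
\frac{dr^2}{F^2}-F^2U^2+r^2\left(g_0-dt^2+U^2\right),\qquad
F^2=r^2+k-\frac{2m}{r^{n-2}},\quad U=\frac{dt-v^\flat}{\sqrt{1-|v|^2}}.
\end{equation}
Here $v$ is a parallel field on $\Sigma$ with $|v|<1$, and $r>r_0$, where $r_0>0$ is the largest zero of $F^2$ and is assumed simple. For $v=0$, which is forced if $k=-1$, these are the static Kottler metrics. For $v\ne0$ they include the rotating black holes of Lemos \cite{Le}.

When the cosmological constant vanishes, uniqueness is known for stationary black holes, and not only for static ones; see \cite{SW,CW} and the recent papers \cite{HKWX,HLLZ}. For negative cosmological constant, most work has concerned the static case $Y=0$. Wang and Wang \cite{WW} single out the classification of static asymptotically hyperbolic manifolds as a major open problem, and derive a reverse Penrose inequality in the spirit of Chru\'sciel and Simon \cite{CS}. For $n=3$, and under topological assumptions on the horizon, static uniqueness was proved by Lee and Neves \cite{LN} and Borghini \cite{Bo} for $k=-1$ and nonpositive mass, and by Harvie and Y.-K. Wang \cite{HW} for $k=0$.

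Beyond the static case, the only uniqueness result for such black holes that we know of is perturbative \cite{K}. There is also reason for caution. For $k=1$ the horizon generator of a Kerr--anti-de Sitter black hole can be spacelike at infinity, and further black holes with a single Killing field, called black resonators, have been found numerically \cite{DSW}. Our main result shows that nothing of this kind happens for non-spherical horizons.

\begin{theorem}\label{main}
Let $(\M,\g)$ be a stationary black hole with $n=3$. Assume that $\Sigma$ has positive genus and that no component of $N$ has smaller genus than $\Sigma$.
\begin{enumerate}
\item If $\Sigma$ has genus at least two, then $(\M,\g)$ is a Kottler spacetime.
\item If $\Sigma$ is a torus and $\xi$ generates the horizon, then $(\M,\g)$ is a boosted Kottler spacetime.
\end{enumerate}
\end{theorem}

We do not assume analyticity, a second Killing field, a sign of the mass, or connectedness of $N$. The core of the proof is the following staticity theorem. For $k=0$ it uses the condition
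\begin{equation}\tag{T}
H^1(\bar M;\R)\to H^1(\Sigma;\R)\ \text{is onto},\qquad H^1(\bar M;\R)\to H^1(N;\R)\ \text{is injective}.
\end{equation}
This holds if $\bar M\cong\Sigma\times[0,1]$. It also holds in case (2) above, by Corollary \ref{topology}.

\begin{theorem}\label{staticity}
Let $(\M,\g)$ be a stationary black hole of any dimension, and suppose that $\xi$ generates the horizon. Assume that $k=-1$, or that $k=0$ and \textup{(T)} holds, or that $k=1$ and $v=0$. Then $|v|<1$, and $\xi$ is timelike and hypersurface orthogonal on all of $\M$.
\end{theorem}

In particular there are no black resonators in these classes. Uniqueness follows in higher dimensions as well. Let $\mathcal Y(\cdot)$ denote the Yamabe invariant of a closed manifold, that is, the supremum of the Yamabe constants of its conformal classes. For a surface, $\mathcal Y=4\pi\chi$.

\begin{cor}\label{alldim}
In Theorem \ref{staticity}, let $k\le0$ and assume that every component $N_j$ of $N$ satisfies
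\begin{equation}\label{yamabe}
\mathcal Y(N_j)\le(n-1)(n-2)\,k\,\vol(\Sigma,g_0)^{\frac2{n-1}}.
\end{equation}
Then $(\M,\g)$ is isometric to one of the spacetimes \eqref{kottler}.
\end{cor}

The hypotheses (T) and \eqref{yamabe} hold, for example, if $\bar M\cong\Sigma\times[0,1]$ and $\Sigma$ is a flat torus \cite{GL} or a hyperbolic $3$-manifold \cite{A}.

Theorem \ref{staticity} is modelled on the theorem of Sudarsky and Wald \cite{SW} for non-rotating asymptotically flat black holes, which relies on the maximal slices of Chru\'sciel and Wald \cite{CW}. Here the horizon may rotate. A slice orthogonal to $\xi$ at infinity then does not close up, and we do not even know at first that $\xi$ is timelike there. We handle both difficulties with a version of the time delay theorem of Gao and Wald \cite{GW} (see also \cite{Wo}) that needs no generic condition. It gives $|v|<1$, and it produces a timelike closed $1$-form in the cohomology class of the missing time function. We then construct maximal slices in that class. At infinity, an energy estimate replaces the barrier assumptions of \cite{CG}.

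We do not treat rotating black holes with $k=1$, or degenerate horizons. In Theorem \ref{main}(2) the Killing horizon is an assumption; it is the usual conclusion of Hawking's rigidity theorem.

Section 2 gives the precise setting. Section 3 contains the causal arguments, and Section 4 the proof of Theorem \ref{staticity}. In Section 5 we study the resulting static manifolds and deduce Corollary \ref{alldim} and Theorem \ref{main}.

\section{Geometry near the horizon and near infinity}

We orient time so that $s$ increases to the future. The symbol $O(\rho^n)$ in an expansion of a metric, a form or a function stands for $\rho^n$ times a tensor that is smooth up to $\rho=0$.

\begin{defn}\label{def}
A solution of \eqref{metric} with $V>0$ on $M$ is a {\it stationary black hole} if it has the following three properties.
\begin{enumerate}
\item[(H)] $g,V,Y$ are smooth up to $N$. On $N$ we have $V=0$, $dV\ne0$, $\mathcal L_Yg=0$, and $Y$ is tangent to $N$.
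\item[(I)] For some defining function $\rho$ of $\Sigma$ in $\bar M$, the metric $\rho^2\g$ extends smoothly to $\I=\R\times\Sigma$ as a Lorentzian metric for which $ds$ is timelike. A neighborhood $\{\rho<\rho_0\}$ of $\I$ has coordinates $(\rho,t,y)\in[0,\rho_0)\times\R\times\Sigma$, with $t$ increasing to the future, in which $\xi=\pl_t+v$ and
\[
\rho^2\g=d\rho^2+\gamma_\rho,\qquad
\gamma_\rho=-\Big(1+\frac{k\rho^2}4\Big)^2dt^2+\Big(1-\frac{k\rho^2}4\Big)^2g_0+O(\rho^n).
\]
\item[(D)] Every point of $\M$ lies on a timelike curve with both endpoints on $\I$.
\end{enumerate}
\end{defn}

Condition (H) describes a spacelike hypersurface that ends on the bifurcation surface of a horizon; recall that $\mathcal L_Yg/2V$ is its second fundamental form, up to sign. Condition (I) is the Fefferman--Graham expansion, and (D) says that $\M$ is the domain of outer communications. By Bochner's formula, $v$ is parallel if $k=0$, and $v=0$ if $k=-1$.

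From now until the proof of Theorem \ref{main}, we assume that $\xi$ generates the horizon. Wherever $\xi$ is timelike we write
\begin{equation}\label{quotient}
\g=-f^2(ds+\theta)^2+h,\qquad f^2=V^2-|Y|^2,\quad \theta=-f^{-2}Y^\flat,\quad h=g+f^2\theta^2 .
\end{equation}
On $N$ both $Y$ and $\mathcal L_Yg$ vanish, hence so does the full derivative of $Y$. Thus $Y$ is $V^2$ times a smooth field. It follows that $\xi$ is timelike near $N$, that $f,\theta,h$ are smooth up to $N$, and that $f$ is a defining function of $N$.

We parametrize future causal curves by $s$, and call the increment $\Delta s$ the {\it duration}. Such a curve satisfies $|\dot x+Y|_g\le V$. The Fermat metric $\hat g=V^{-2}g$ is smooth up to $\Sigma$ and complete on $M\cup\Sigma$, and $|Y|_{\hat g}$ is bounded. Therefore
\begin{equation}\label{speed}
|\dot x|_{\hat g}\le C .
\end{equation}
By Arzel\`a--Ascoli, causal curves of bounded duration that start in a compact set subconverge to a causal curve. This is also true in any covering space. Finally, (D) and compactness give:
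\begin{enumerate}
\item[(D$'$)] Every point over $\{V\ge\delta\}$ can be joined to $\I$, both to the future and to the past, by a causal curve of duration at most $C(\delta)$. Near $\Sigma$ the duration can be taken to be at most $C\rho$.
\end{enumerate}

\section{Causality and the velocity of the horizon}

\begin{lem}\label{delay}
Every causal curve in $\M\cup\I$ with both endpoints on $\I$ is homotopic, with fixed endpoints, to a causal curve in $\I$.
\end{lem}

\begin{proof}
We pass to the universal cover and keep the same notation, so that $\I$ may now be disconnected. Let $p=(t_p,y_p)\in\I$, and let $\R\times\Sigma'$ be a component of $\I$ that meets $J^+(p)$. For $y\in\Sigma'$ put
\[
\mathsf T(y)=\min\{t:(t,y)\in J^+(p)\}.
\]
The minimum exists because $J^+(p)$ is closed and $t-s$ is bounded on $\I$. The function $\mathsf T$ is $1$-Lipschitz. We must show that the open set
\[
\mathcal U=\{y\in\Sigma':\mathsf T(y)<t_p+d_{g_0}(y_p,y)\}
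\]
is empty, where $d_{g_0}=\infty$ between different components.

Let $y\in\mathcal U$, and let $\gamma$ be a causal curve from $p$ to $q=(\mathsf T(y),y)$. Double $\rho^2\g$ across $\I$. Since $\gamma_\rho$ has no linear term, the doubled metric is $C^2$ and $\I$ is totally geodesic. Causal curves in the double fold back to causal curves in $\M\cup\I$. By the minimality of $\mathsf T(y)$, it follows that $q\notin I^+(p)$ in the double. Hence $\gamma$ is a null geodesic with no point conjugate to $p$ before $q$. It is not contained in $\I$, so it is nowhere tangent to $\I$. As it stays in one half of the double, it meets $\I$ only at $p$ and $q$, and does so transversally.

Consequently the $\g$-affine parameter of $\gamma$ ranges over all of $\R$. Let $a^{n-1}>0$ be the $\g$-area element of the light cone of $p$ along $\gamma$. Since $\Ric(\g)$ vanishes on null vectors, the Raychaudhuri equation shows that $a$ is concave. A positive concave function on $\R$ is constant. So the area element $(\rho a)^{n-1}$ with respect to $\rho^2\g$ vanishes at $q$, and $q$ is conjugate to $p$.

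Consider the map that sends a null direction at $p$ to the $\Sigma'$-coordinate of the first return of its geodesic to $\I$. By transversality, it is a smooth map from an open subset of $S^{n-1}$ to the $(n-1)$-manifold $\Sigma'$. We have shown that every $y\in\mathcal U$ is a critical value. By Sard's theorem the open set $\mathcal U$ is empty.
\end{proof}

The first assertion below is topological censorship \cite{GSWW}.

\begin{cor}\label{topology}
The map $\pi_1(\Sigma)\to\pi_1(\bar M)$ is onto. If $n=3$, $\Sigma$ is a torus, and some component of $N$ is not a sphere, then \textup{(T)} holds.
\end{cor}

\begin{proof}
In the universal cover, different components $\I_j$ of $\I$ are not causally related, by Lemma \ref{delay}. Together with (D), this shows that the open sets $I^+(\I_j)$ are disjoint and cover the interior. So there is only one component, which proves the first assertion.

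In particular $H^1(\bar M)\to H^1(\Sigma)$ is injective. In the second case, duality gives $b_1(\bar M)\ge\frac12b_1(\pl\bar M)\ge2$, so this map is bijective. Given $0\neq c\in H^1(\bar M)$, choose $c'$ with $\int_\Sigma c\wedge c'\ne0$. By Stokes' theorem $\int_Nc\wedge c'\ne0$, so $c|_N\ne0$.
\end{proof}

\begin{prop}\label{timeform}
Under the assumptions of Theorem \ref{staticity}, we have $|v|<1$. Moreover, there is a smooth closed $1$-form $\eta$ on $\bar M$ such that $\omega=ds+\eta$ is positive on future causal vectors, and
\[
\omega=\frac{dt-v^\flat}{1-|v|^2}\qquad\text{near }\I.
\]
\end{prop}

\begin{proof}
In all cases $v$ is parallel. Put $b=|v|$. Near $\I$, the function $t-s$ and the closed form $v^\flat-b^2ds$ descend to the orbit space $\bar M$. Extend the first to a smooth function on $\bar M$; this defines $t$ on $\M\cup\I$. Extend the second to a closed form $\eta'$ on $\bar M$, using (T) if $v\ne0$ and taking $\eta'=0$ otherwise. Then $\lambda=b^2ds+\eta'$ is a closed extension of $v^\flat$.

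{\it Step 1: $b<1$.} We may assume $v\ne0$. On future causal vectors tangent to $\I$ we have $\lambda\le b\,dt$. By Lemma \ref{delay},
\[
\int_\gamma\lambda\le b\int_\gamma dt
\]
for every future causal curve $\gamma$ with endpoints on $\I$. The class of $\eta'$ is nonzero on $\Sigma$, and hence on $N$ by (T). So there is a loop in $M$, close to $N$, over which $\eta'$ has integral $P>0$. Since $\xi$ is timelike there, the loop lifts to a timelike curve of some duration $S>0$. Traverse it $j$ times, and join the two ends to $\I$ by (D$'$). This gives $j(b^2S+P)\le jbS+C$ for all $j$. Thus $b^2<b$.

{\it Step 2: integral estimates.} Let $\omega_0=(dt-\lambda)/(1-b^2)$. It is the sum of $ds$ and a smooth closed form on $\bar M$. Put $E_\delta=\{V<\delta\}\cup\{\rho<\delta\}$. There are $c,\delta_0>0$ such that $\omega_0\ge c\,ds$ on future causal vectors over $\bar E_{\delta_0}$. Near $\Sigma$ this holds because $b<1$, and near $N$ because $|\dot x|_g\le CV$. By Lemma \ref{delay}, $\int_\gamma\omega_0\ge c\,\Delta s$ for future causal curves with endpoints on $\I$. We deduce the following for future causal curves $\gamma$.
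\begin{enumerate}
\item[(a)] We always have $\int_\gamma\omega_0\ge c\,\Delta s-C$.
\item[(b)] For some $\delta\in(0,\delta_0)$, we have $\int_\gamma\omega_0\ge\frac c2\Delta s$ whenever both endpoints lie over $\bar E_\delta$.
\end{enumerate}
For (a), discard the initial and final arcs that lie over $\{V<\delta_0\}$, and extend the rest to $\I$ by (D$'$). For (b), we may assume that $\gamma$ leaves $E_{\delta_0}$. Then $\Delta s\ge s_0$ for some $s_0>0$ independent of small $\delta$. If one endpoint is near $N$, then $\Delta s\to\infty$ as $\delta\to0$ by \eqref{speed}, and (a) applies. If both are near $\Sigma$, extend $\gamma$ to $\I$ by arcs of duration at most $C\delta$ to obtain $\int_\gamma\omega_0\ge c\,\Delta s-C\delta$.

{\it Step 3: construction of $\omega$.} We widen the light cones, as is customary in constructions of smooth time functions (cf. \cite{FS}). Call a piecewise smooth curve $\epsilon$-causal if $|\dot x+Y|_g<(1+\epsilon)V$. Put $\omega_1=\omega_0-\frac c4ds$ and $B=M\setminus E_\delta$, which is compact. We claim that, for small $\epsilon$, the integral of $\omega_1$ over $\epsilon$-causal curves is bounded below, and is nonnegative if both endpoints lie over $E_\delta$.

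Since $\omega_1>0$ on $\epsilon$-causal vectors over $E_{\delta_0}$, it suffices to consider arcs that stay over $B$. By (a), there is $L$ such that $\int\omega_1\ge1$ on causal curves of duration in $[L,2L]$. By Arzel\`a--Ascoli, $\int\omega_1>0$ on $\epsilon$-causal arcs over $B$ with such durations, if $\epsilon$ is small. Subdividing, we get the same for all durations $\ge L$. This proves the lower bound. Now take an arc of duration $\le L$ with endpoints over $\pl B$. Either it stays over $E_{\delta_0}$, or its duration is bounded below by a positive constant. In the second case (b) and Arzel\`a--Ascoli give $\int\omega_1>0$ for small $\epsilon$. This proves the claim.

Let $w_0(x)$ be the infimum of $\int\omega_1$ over $\epsilon$-causal curves that start over $x$ and end over $E_\delta$. The function $w_0$ is bounded and upper semicontinuous, and it vanishes on $E_\delta$. For every $\epsilon$-causal curve $\gamma$ from $x$ to $x'$,
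\begin{equation}\label{monotone}
\int_\gamma\omega_1+w_0(x')-w_0(x)\ge0 .
\end{equation}
Choose compactly supported vector fields $X_1,\dots,X_l$ that span $TM$ near $B$. For $a\in\R^l$, let $\Phi_a$ be the time-one flow of $\sum a_iX_i$. Put
\[
w_1(x)=\int w_0(\Phi_a(x))\,\chi(a)\,da,
\]
where $\chi\ge0$ is a mollifier with small support. Then $w_1$ has compact support in $M$, and it is smooth because $a\mapsto\Phi_a(x)$ is a submersion for $x$ near $B$. For small $a$, the map $\mathrm{id}\times\Phi_a$ sends causal curves to $\epsilon$-causal curves, and it changes $\omega_1$ by at most $\frac c8ds$ on causal vectors. Averaging \eqref{monotone} gives $\omega_0+dw_1\ge\frac c8ds$ on future causal vectors. We take $\omega=\omega_0+dw_1$.
\end{proof}

We use $\omega$ to remove the rotation. Let $\g'$ be the metric on $\R\times M$ obtained from \eqref{metric} by substituting $ds-\eta$ for $ds$. The locally defined map $(s,x)\mapsto(s+\int^x\eta,x)$ is an isometry from $\g$ to $\g'$. It preserves $\xi$ and pulls $ds$ back to $\omega$. Hence $ds$ is timelike for $\g'$, and $\g'$ is again of the form \eqref{metric}. It satisfies (H) with $Y|_N=0$, as well as (D), (D$'$) and \eqref{speed}. In \eqref{quotient}, $f$ and $h$ are unchanged and $\theta$ is replaced by $\theta-\eta$. After multiplying $s$ by $\sqrt{1-|v|^2}$, condition (I) gives the following expansions for $\g'$ near $\Sigma$:
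\begin{equation}\label{expansion}
\begin{gathered}
\rho f=1+\frac{k\rho^2}4+O(\rho^n),\qquad\theta=O(\rho^n),\\
\rho^2h=d\rho^2+\Big(1-\frac{k\rho^2}4\Big)^2g_v+O(\rho^n),\qquad g_v=g_0+\frac{v^\flat\otimes v^\flat}{1-|v|^2}.
\end{gathered}
\end{equation}

\section{Maximal hypersurfaces and staticity}

In this section we work with $\g'$, and call it $\g$. We need the gradient estimates of Bartnik \cite[Section 3]{Ba1}, \cite[Theorem 3.1]{Ba2}.

\begin{lem}\label{bartnik}
Let $S$ be a compact spacelike hypersurface with boundary in a Lorentzian manifold, whose mean curvature is the restriction of an ambient function $H$. Let $\tau$ be a function with timelike gradient. Let $\nn$ and $T$ be the future unit normals of $S$ and of the level sets of $\tau$, and put $\nu=-\langle T,\nn\rangle$. Consider the quantities $\Ric$, $H$, $dH$, $|d\tau|^{-1}$, and $\tau$ with its first three covariant derivatives, all measured with $\g+2T^\flat\otimes T^\flat$.
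\begin{enumerate}
\item If $\tau<0$ on $\pl S$ and these quantities are bounded by $C_0$ on $S\cap\{\tau\ge0\}$, then $\nu\le C(n,C_0,\delta)$ on $S\cap\{\tau\ge\delta\}$ for each $\delta>0$.
\item If $\tau=0$ on $\pl S$, and these quantities on $S$ and the mean curvature vector of $\pl S$ are bounded by $C_0$, then $\nu\le C(n,C_0)$ on $S$.
\end{enumerate}
\end{lem}

By a {\it graph} we mean a spacelike hypersurface of the form $S=\{s=u(x)\}$. Along $S$ we write $\xi=\varphi\,\nn+\beta$ with $\beta$ tangent; then $\varphi>0$. In the two ends, where $\xi$ is timelike, put
\[
\alpha=du+\theta,\qquad\sigma=f|\alpha|_h<1.
\]
There the induced metric is $h-f^2\alpha^2$, and $\varphi=f/\sqrt{1-\sigma^2}$ and $|\beta|=\sigma\varphi$. The graph is maximal there if and only if
\begin{equation}\label{maximal}
Q(u):=\dv_h\Big(\frac{f^2\alpha}{\sqrt{1-\sigma^2}}\Big)=0 .
\end{equation}

\begin{prop}\label{existence}
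There is a smooth maximal graph $S=\{s=u\}$ over $M$ such that $u$ is bounded and, for some $\rho_1>0$,
\[
|u|\le C\rho\ \text{ on }\{\rho<\rho_1\},\qquad\int_{\{\rho<\rho_1\}}\sigma^2\,d\vol_h<\infty .
\]
\end{prop}

\begin{proof}
{\it Step 1: the Dirichlet problem.} For small $\epsilon$, let $\Omega_\epsilon$ be the compact domain obtained from $M$ by removing the collars $\{f<\epsilon\}$ of $N$ and $\{\rho<\epsilon\}$ of $\Sigma$. Consider a graph over $\Omega_\epsilon$ with $u=0$ on $\pl\Omega_\epsilon$. The function $s-u$ increases along future causal curves. Following the curves in (D$'$) until they first reach $\R\times\pl\Omega_\epsilon$, we obtain
\begin{equation}\label{height}
|u|\le C(\delta)\ \text{ on }\{V\ge\delta\},\qquad|u|\le C\rho\ \text{ near }\Sigma,
\end{equation}
with constants independent of $\epsilon$.

Let $H_0(x)$ be the mean curvature of the level sets of $s$. We solve $H=aH_0$ with zero boundary values by the continuity method, starting from $u=0$ at $a=1$ and ending at $a=0$. The mean curvature of a graph is the divergence of a vector field that depends only on $(x,du)$. So its linearization is elliptic with no zeroth order term, and the set of admissible $a$ is open.

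For closedness, fix a $\xi$-invariant timelike field $Z$ with $ds(Z)=1$ that equals $\xi$ in both ends. Each solution meets every orbit of $Z$ over $\Omega_\epsilon$ exactly once, so it is also a graph along $Z$. By \eqref{height} and Lemma \ref{bartnik}(2) with $\tau=s$, these $Z$-graphs have bounded height and are uniformly spacelike. Standard estimates for quasilinear equations \cite[Chapters 6 and 13]{GT} then give smooth subconvergence. On a limit we have $\varphi\ge0$, and $\varphi>0$ on the boundary. Since the equation $H=aH_0$ is $\xi$-invariant, $\varphi$ solves its linearization. Hence $\varphi>0$ by the strong maximum principle. The projection of the limit along $\xi$ is therefore a covering of $\Omega_\epsilon$. It has one sheet over the boundary, so the limit is a graph. This yields a maximal graph $u_\epsilon$ over $\Omega_\epsilon$.

{\it Step 2: uniform estimates.} For constants $A$ and $B$,
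\[
Q(A\mp Bf)=2f\big(\langle\theta,df\rangle\mp B|df|^2\big)+O(f^2)\qquad\text{near }N.
\]
Fix $B$ large. On a thin collar of $N$, the functions $\pm(A-Bf)$ are then spacelike strict super- and subsolutions. With \eqref{height}, the comparison principle gives $|u_\epsilon|\le C$ on all of $\Omega_\epsilon$.

Given a compact set in $M$, choose a smooth function $\psi$ that equals $-1$ on this set, $1$ near $\Sigma$, and $\log(1/V)$ near $N$. Then $|d\psi|_{\hat g}$ is bounded. By \eqref{speed}, the functions $\tau_\pm=\pm s-\delta\psi$ have timelike gradient for small $\delta>0$. By the height bounds, the part of the graph of $u_\epsilon$ where $\tau_\pm\ge0$ lies in a compact set independent of $\epsilon$. At each point of the graph over the given set, $\tau_+\ge\delta$ or $\tau_-\ge\delta$. By Lemma \ref{bartnik}(1), the graphs are uniformly spacelike over compact sets.

As in Step 1, a subsequence converges locally smoothly, as $Z$-graphs, to a maximal hypersurface $S$ with $\varphi>0$. The projection $S\to M$ is a proper local diffeomorphism with one sheet over the ends. So $S$ is a graph, and it inherits the height bounds.

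{\it Step 3: the energy.} Choose $\rho_1$ so that $\sigma_0:=f|\theta|_h\le\frac14$ on $\{\rho\le\rho_1\}$. Multiply \eqref{maximal} for $u_\epsilon$ by $u_\epsilon$ and integrate over $\{\epsilon\le\rho\le\rho_1\}$. The boundary term at $\rho=\rho_1$ is bounded by Step 2, and the other one vanishes. The integrand satisfies
\[
\frac{f^2\langle\alpha,du_\epsilon\rangle}{\sqrt{1-\sigma^2}}\ge\frac{\sigma^2-\sigma\sigma_0}{\sqrt{1-\sigma^2}}\ge\frac12\sigma^2-5\sigma_0^2 .
\]
By \eqref{expansion}, $\sigma_0\le C\rho^n$, so $\sigma_0^2$ is integrable. Fatou's lemma finishes the proof.
\end{proof}

\begin{lem}\label{ends}
On the graph $S$ we have $\sigma\le C\rho^{n-1}$ near $\Sigma$, and $\sup\sigma<1$ near $N$.
\end{lem}

\begin{proof}
Let $x_0\to\Sigma$. On the unit $h$-ball about $x_0$, consider
\[
\hat u=\frac{u-u(x_0)}{\rho(x_0)}.
\]
These balls have bounded geometry. We have $|d\hat u|_h\le C$ because $S$ is spacelike, and $\int|d\hat u|_h^2\to0$ by Proposition \ref{existence}. Hence $\hat u\to0$ uniformly. For a small fixed $c>0$, apply Lemma \ref{bartnik}(1) over the ball with
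\[
\tau=\frac{s-u(x_0)}{\rho(x_0)}+c\,\big(1-4d_h(x_0,\cdot)^2\big).
\]
It shows that $\sigma$ stays away from $1$ near $\Sigma$. Thus \eqref{maximal} is uniformly elliptic there. Interior $C^{1,\mu}$ estimates and $\hat u\to0$ now give $\sigma\to0$ at $\Sigma$.

Write \eqref{maximal} as
\[
\Big(h^{ij}+\frac{f^2\alpha^i\alpha^j}{1-\sigma^2}\Big)\na_i\alpha_j+\Big(2+\frac{\sigma^2}{1-\sigma^2}\Big)\langle d\log f,\alpha\rangle=0 .
\]
By \eqref{expansion}, this is a linear equation $Pu=q$ with $|q|\le C\rho^{n+1}$, where $P$ has no zeroth order term and
\[
P(\rho^n)=(-n+o(1))\rho^n .
\]
Since $u\to0$ at $\Sigma$, the maximum principle gives $|u|\le C\rho^n$. Interior estimates on unit balls give $|du|_h\le C\rho^n$. Hence $\sigma\le C\rho^{n-1}$.

Near $N$ we use coordinates $(f,y)$, with $y$ local coordinates on $N$. Given $x_0=(d,y_0)$ with $d$ small, put
\[
\tau=s-u(x_0)+1-c\log\frac{f^2+d^2+|y-y_0|^2}{2fd}.
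\]
The differential of the logarithm has $h$-norm at most $C/f$. So $d\tau$ is timelike, uniformly in $x_0$, for a small fixed $c>0$. At the point of $S$ over $x_0$ we have $\tau=1$. Since $u$ is bounded, there is $L$ independent of $x_0$ such that $\tau<0$ on $S$ outside the region $\{d/L<f<Ld,\ |y-y_0|<Ld\}$. Over this region, $d^{-2}\g$ and $\tau$ satisfy the bounds of Lemma \ref{bartnik}(1) uniformly. Hence $\sigma(x_0)$ stays away from $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{staticity}]
Let $K$ be the second fundamental form of $S$. The Killing equation gives $\na_i\beta_j+\na_j\beta_i=-2\varphi K_{ij}$. Since $S$ is maximal, the Codazzi equation gives $\dv K=0$. So we have the identity of Sudarsky and Wald \cite{SW},
\[
\dv\big(K(\beta,\cdot)\big)=-\varphi|K|^2 .
\]
Let $\zeta$ be a compactly supported cutoff function that equals $1$ away from the ends. Multiplying by $\zeta^2$ and using the Cauchy--Schwarz inequality and Lemma \ref{ends}, we get
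\[
\int_S\zeta^2\varphi|K|^2\le4\int_S\frac{|\beta|^2}\varphi|\na\zeta|^2\le C\int\sigma^2f\,|d\zeta|_h^2\,d\vol_h .
\]
Near $\Sigma$, let $\zeta$ pass from $0$ to $1$ on $\{\epsilon<\rho<2\epsilon\}$. This contributes at most $C\epsilon^{n-2}$ to the right side. Near $N$, take $\zeta=\log(f/\epsilon^2)/|\log\epsilon|$ on $\{\epsilon^2<f<\epsilon\}$. This contributes at most $C/|\log\epsilon|$. Letting $\epsilon\to0$, we find $K=0$. In particular $\beta$ is a Killing field of $S$.

We claim that $|\na\beta|\to0$ at $N$. Take points at $h$-distance $d_j\to0$ from $N$, and rescale $\g$ by $d_j^{-2}$ about them. A subsequence converges locally smoothly to a Rindler wedge
\[
-\kappa^2z^2ds^2+dz^2+|dy|^2,\qquad z>0,\quad y\in\R^{n-1},
\]
with $\kappa>0$. By Lemma \ref{ends} and elliptic estimates, $S$ subconverges smoothly to a totally geodesic spacelike graph on which $s$ is bounded. This graph lies in a hyperplane
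\[
z\sinh\kappa s=c_1z\cosh\kappa s+\langle c_2,y\rangle+c_3 .
\]
Letting $z\to0$ gives $c_2=0$ and $c_3=0$. So $s$ is constant on the limit, which is therefore orthogonal to $\pl_s$. As $|\na\beta|$ is scale invariant, the claim follows.

By \eqref{quotient}, the curvature of $\g$ is at most $C/f$ near $N$, in orthonormal frames containing $\xi/f$. By the Gauss equation and Lemma \ref{ends}, the same bound holds for the curvature of $S$. Being a Killing field, $\beta$ satisfies $|\na^2\beta|\le C|\beta|/f$. Follow an $h$-geodesic normal to $N$, with arclength $z$, and let $p(z)$ be the supremum of $|\na\beta|$ over $(0,z]$. Both $\beta$ and $\na\beta$ tend to zero as $z\to0$. Integrating twice, we get $|\beta|\le Czp(z)$ and then $p(z)\le Czp(z)$. So $\beta$ and $\na\beta$ vanish at some point, and $\beta\equiv0$.

Thus $\xi=\varphi\,\nn$ along $S$. Every orbit of $\xi$ meets $S$, so $\xi$ is timelike and hypersurface orthogonal everywhere. These are local properties, so they also hold for the original metric. The bound $|v|<1$ was proved in Proposition \ref{timeform}.
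\end{proof}

\section{Static manifolds with flat or hyperbolic infinity}

By Theorem \ref{staticity}, the quotient $(M,h,f)$ is a static manifold:
\[
\na^2f=f(\Ric+nh),\qquad\Delta f=nf .
\]
It is smooth up to $N=\{f=0\}$ and satisfies \eqref{expansion}. The horizon is totally geodesic, and $w=|\na f|$ is a positive constant on each of its components. Let $\kappa$ be the largest of these surface gravities, attained on the component $N_1$.

Assume $k\le0$, and let $r_0$ be the positive root of $nr^2-2\kappa r+(n-2)k=0$. This is the horizon radius of the Kottler metric with surface gravity $\kappa$. In that metric $w=W(f)$, where $W$ is a smooth, positive, even function.

The next result adapts the gradient comparison of Chru\'sciel and Simon \cite{CS} and the area comparison of Borghini \cite{Bo}, which require nonpositive mass. To avoid that restriction, we apply the maximum principle to a pointwise mass parameter; compare the virtual mass of \cite{BM}. For $n=3$ and $k=0$ one could use \cite{HW} instead.

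\begin{prop}\label{static}
Either $(M,h,f)$ is a Kottler manifold with conformal infinity $(\Sigma,g_v)$, or
\[
R^{N_1}>\frac{(n-1)(n-2)k}{r_0^2}\quad\text{on }N_1\qquad\text{and}\qquad\vol(N_1)\le r_0^{n-1}\vol(\Sigma,g_v).
\]
\end{prop}

\begin{proof}
{\it Step 1: $w\le W(f)$.} Where $w>0$, let $e=\na f/w$ and $w_e=\langle\na w,e\rangle$, and let $A$ be the second fundamental form of the level sets of $f$. Then $w\operatorname{tr}A=nf-w_e$. The Bochner formula and the static equations give
\begin{equation}\label{bochner}
\Delta w=\frac{|\na w|^2-w_e^2}w+w|A|^2+\frac{ww_e}f\ge\frac{(nf-w_e)^2}{(n-1)w}+\frac{ww_e}f .
\end{equation}
For $\ell\le0$, define $r>0$ and $\mu_\ell$ as functions of $(f,w)$ by
\begin{equation}\label{mu}
nr^2-2rw=(n-2)(f^2-\ell),\qquad(n-2)\mu_\ell=r^{n-1}(w-r).
\end{equation}
For $w>0$ we have $\pl\mu_\ell/\pl w=r^{n-1}w/(nr-w)>0$. The level curve $\mu_\ell=m$ is given by
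\[
f^2=\ell+r^2-2mr^{2-n},\qquad w=r+(n-2)mr^{1-n},
\]
which are the Kottler relations. Written as $w=W_m(f)$, it satisfies the equality case of \eqref{bochner}:
\begin{equation}\label{ode}
nfW_m'+W_m^2W_m''=\frac{(nf-W_mW_m')^2}{(n-1)W_m}+\frac{W_m^2W_m'}f .
\end{equation}
Now regard $\mu=\mu_\ell(f,w)$ as a function on $M$. Substitute $w=W_\mu(f)$ in \eqref{bochner} and use \eqref{ode}. All terms without a derivative of $\mu$ cancel, so $\Delta\mu\ge-C|\na\mu|$ locally on $\{w>0\}$.

Take $\ell<k$. By \eqref{expansion}, $w^2-f^2\to-k$ at $\Sigma$. So \eqref{mu} gives
\[
(r-w)\big(nr+(n-2)w\big)\to(n-2)(k-\ell)>0 ,
\]
and hence $\mu\to-\infty$ at $\Sigma$. At a critical point of $f$,
\[
\mu=\mu_\ell(f,0)\le\mu_\ell(0,0)<\mu_\ell(0,\kappa).
\]
On $N$ we have $\mu\le\mu_\ell(0,\kappa)$. By the strong maximum principle, this bound holds on $M$. Letting $\ell\uparrow k$, we obtain $\mu_k(f,w)\le\mu_k(0,\kappa)$, which means $w\le W(f)$.

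{\it Step 2: the volume of the horizon.} Put
\[
G(a)=\int_Nw+n\int_{\{f<a\}}f .
\]
For regular values $a$ we have $G(a)=\int_{\{f=a\}}w$. By the coarea formula and Step 1, for almost every $a$,
\[
G'(a)\ge na\int_{\{f=a\}}\frac1w\ge\frac{na}{W(a)^2}\,G(a).
\]
In the Kottler model, $G_0=r^{n-1}W$ satisfies the corresponding equality. Since $G$ is monotone, it follows that $G/G_0$ is nondecreasing. By \eqref{expansion}, its limit at infinity is $\vol(\Sigma,g_v)$. At $a=0$ this gives $\kappa\vol(N_1)\le\kappa r_0^{n-1}\vol(\Sigma,g_v)$.

{\it Step 3: the dichotomy.} Let $D=w-W(f)\le0$. Subtracting \eqref{ode} from \eqref{bochner} gives
\[
\mathcal LD:=\Delta D-\frac{\langle\na f,\na D\rangle}f\ge-C\big(|\na D|+|D|\big).
\]
This holds locally on $\{w>0\}$, and uniformly near $N_1$ because $W'/f$ is bounded there. By the strong maximum principle, either $D\equiv0$ or $D<0$ on $M$.

If $D\equiv0$, then $f$ has no critical points and equality holds in \eqref{bochner}. So the level sets are umbilic with mean curvature $(n-1)f/r$, and $h=f^{-2}dr^2+r^2g_N$ for a fixed metric $g_N$. By \eqref{expansion}, $g_N$ is isometric to $g_v$. This is the first alternative.

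Suppose $D<0$, and let $\psi=f^2+\Lambda f^3$. Then $\mathcal L\psi=3\Lambda fw^2+O(f^2)$. So for $\Lambda$ large, $\mathcal L\psi>C(|\na\psi|+\psi)$ on a thin collar of $N_1$. For small $\epsilon>0$, we have $D+\epsilon\psi\le0$ on the boundary of this collar. At a positive interior maximum we would have $|\na D|=\epsilon|\na\psi|$ and $|D|<\epsilon\psi$, hence $\mathcal L(D+\epsilon\psi)>0$. This is impossible, so $D\le-\epsilon f^2$ near $N_1$.

On the other hand, $w^2=\kappa^2+(\Ric(e,e)+n)f^2+O(f^3)$ near $N_1$, and the Gauss equation reads $R^{N_1}=-n(n-1)-2\Ric(e,e)$. Comparing with the same expansion in the model, we get
\[
w^2-W(f)^2=-\frac12\Big(R^{N_1}-\frac{(n-1)(n-2)k}{r_0^2}\Big)f^2+O(f^3).
\]
The strict bound on $R^{N_1}$ follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{alldim}]
Suppose that the second alternative of Proposition \ref{static} holds. If $\min R^{N_1}>0$, then $\mathcal Y(N_1)>0$. Otherwise $k=-1$ and $g_v=g_0$, and H\"older's inequality (Gauss--Bonnet if $n=3$) gives
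\[
\mathcal Y(N_1)\ge\min R^{N_1}\cdot\vol(N_1)^{\frac2{n-1}}>-(n-1)(n-2)\vol(\Sigma,g_0)^{\frac2{n-1}} .
\]
Both cases contradict \eqref{yamabe}. So $M\cong(r_0,\infty)\times\Sigma$, with $f=F$ and $h=F^{-2}dr^2+r^2g_v$.

Return to the original spacetime. By Section 4, its metric is $-f^2\varpi^2+h$, where $\varpi=\sqrt{1-|v|^2}\,\omega-du$ is closed. Near $\I$ we have $\varpi=U-du$. The spacetime \eqref{kottler} has the same $f$ and $h$, with $U$ in place of $\varpi$. Thus $\varpi$ and $U$ are flat connections on $\R$-bundles over $M$. They have the same holonomy, since $M$ retracts onto a collar of $\Sigma$. An isomorphism of these flat bundles is the required isometry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Gauss--Bonnet, the assumption on the genus of the components of $N$ is exactly \eqref{yamabe}.

In case (1) we have $k=-1$. By (H), the restriction of $Y$ to $N$ is a Killing field. Every component of $N$ has negative Euler characteristic, so this field vanishes. Hence $\xi$ generates the horizon, and Corollary \ref{alldim} applies with $v=0$.

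In case (2) we have $k=0$, and (T) holds by Corollary \ref{topology}. So Corollary \ref{alldim} applies again.
\end{proof}

\end{document}
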